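# Calderón's problem for piecewise Lipschitz conductivities with unknown interfaces, from one boundary patch

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$, we prove that measurements on one arbitrarily small boundary patch determine a piecewise Lipschitz scalar conductivity. The pieces and the interfaces are all unknown, and the interfaces may be fractal. The same data determine the grounded, inaccessible part of the boundary, including embedded obstacles.

## 1. Results

Throughout, $n\ge 3$ and functions are real. A *conductivity* is a measurable scalar function bounded above and below by positive constants. It is *Lipschitz on a set* if it agrees almost everywhere there with a Lipschitz conductivity on $\mathbb R^n$.

### Previous results

* **Full data, no jumps.** Uniqueness holds for smooth [SU], Lipschitz [CR] and $W^{1,n}$ conductivities [Ha, CJLT]. For $n=3$ it holds in $C^{0,\alpha}$ with $\alpha>0.8146\ldots$ [L]. Claret, Hinz and Rozanova-Pierrat [CHR] treat Lipschitz conductivities on extension domains with exterior corkscrews.
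* **Jumps.** Uniqueness holds for piecewise constant [D] and piecewise analytic conductivities [KV], and for an inclusion in a *known* background [I1].
* **Partial data.** After results under geometric restrictions [KSU, I2, UW], the preprint [O1] proves uniqueness from an arbitrary patch for $C^\infty$ metrics and conductivities on smooth domains.
* **A limit.** Uniqueness for bounded measurable conductivities holds in the plane [AP] but fails for $n=3$ [O2].

These results leave open the basic model of a body made of several unknown, non-analytic materials. To my knowledge it was open even for full data, smooth pieces and smooth interfaces.

### New results

**Definition.** A conductivity $\gamma$ is *piecewise Lipschitz* on an open set $Y$ if there are relatively closed sets $Z\subset\Sigma\subset Y$ such that:

1. $|\Sigma|=0$, and $Z$ has topological dimension at most $n-2$;
2. every point of $Y\setminus Z$ has arbitrarily small open neighbourhoods $O$ such that $O\setminus\Sigma$ has at most two components, on each of which $\gamma$ is Lipschitz.

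For a bounded domain $\Omega$, define the Dirichlet-to-Neumann energy by
$$\mathcal E_{\Omega,\gamma}(f)=\min\Big\{\int_\Omega\gamma|\nabla u|^2:\ u-f\in H^1_0(\Omega)\Big\}.$$

**Theorem A.** Let $\Omega_1,\Omega_2\subset\mathbb R^n$ be bounded domains. Let $B_0$ be a ball such that $\Omega_1\cap B_0=\Omega_2\cap B_0$ is nonempty and not dense in $B_0$. Let $\gamma_j$ be piecewise Lipschitz on $\Omega_j$ and Lipschitz on $\Omega_j\cap B_0$. If
$$\mathcal E_{\Omega_1,\gamma_1}(f)=\mathcal E_{\Omega_2,\gamma_2}(f)\qquad\text{for all }f\in C_c^\infty(B_0),$$
then $\Omega_1=\Omega_2$ up to a set of capacity zero, and $\gamma_1=\gamma_2$ almost everywhere.

For example, partition a Lipschitz domain into finitely many Lipschitz cells, and let $\gamma$ be Lipschitz on each. A cell has density $1/2$ at $\mathcal H^{n-1}$-almost every point of its boundary. So the set $Z$ where three cells meet is $\mathcal H^{n-1}$-null, and hence has dimension at most $n-2$ [HW]. For the same reason, every boundary patch contains a smaller patch adjacent to only one cell. Thus **the local Dirichlet-to-Neumann map on any patch determines $\gamma$ in this class, with no knowledge of the partition**. The definition also allows homeomorphic images of such partitions, provided the interfaces have zero volume.

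Theorem A is new even for Lipschitz conductivities without interfaces on a known smooth domain. It does not contain the anisotropic, Hölder or $W^{1,n}$ results above.

There is also an interior version. Let $\gamma_j$ be conductivities on bounded domains $X_j$. Put $L_j=-\nabla\cdot\gamma_j\nabla$, with inverse $G_j:H^{-1}(X_j)\to H^1_0(X_j)$. For measurable $W\subset X_1\cap X_2$, a *source on $W$* is a functional $v\mapsto\int_W(gv+F\cdot\nabla v)$ with $g,F\in L^2(W)$. Write
$$\gamma_1\sim_W\gamma_2$$
if $\gamma_1=\gamma_2$ a.e. on $W$, and $G_1\mathsf f=G_2\mathsf f$ a.e. on $W$ for every source $\mathsf f$ on $W$.

**Theorem B.** Let $\gamma_1,\gamma_2$ be piecewise Lipschitz on a domain $Y\subset X_1\cap X_2$, and merely measurable elsewhere. If $\gamma_1\sim_U\gamma_2$ for a nonempty open $U\subset Y$, then $\gamma_1\sim_Y\gamma_2$.

### Method and credit

The idea taken from [CHR] is that a rough boundary can be removed. One formulates the data without a surface measure, determines boundary values using singular solutions (following [A]), and extends both conductivities by the same Lipschitz function. Section 6 does this at unknown interior interfaces. Averaging the pole makes the corkscrew and measure density conditions unnecessary.

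To advance between interfaces we need the following statement, which assumes no regularity outside one ball.

**Theorem C.** Let $\gamma_1,\gamma_2$ be Lipschitz on a ball $B\subset X_1\cap X_2$. If $\gamma_1\sim_U\gamma_2$ for a nonempty open $U\subset B$, then $\gamma_1=\gamma_2$ on $B$.

Sections 3–5 prove this. The strategy of continuing a mixed Green kernel, transferring solutions on shrinking balls, and comparing degree-raising and degree-lowering operators is due to [O1]; see also [PSU]. That proof uses smooth coefficients. Here a maximum principle with Möbius weights and a div–curl estimate allow us to use only one bounded derivative. No result of [O1] is assumed.

## 2. Preliminaries

Write $B_r=B(0,r)$, and $\operatorname{tr}_\Pi$ for the trace of a quadratic form on a two-dimensional subspace $\Pi$. We use the following standard facts about $L=-\nabla\cdot\gamma\nabla$ with $\gamma$ Lipschitz.

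**(E)** Interior $W^{2,p}$ and $C^{1,1/2}$ estimates hold, as do $H^2$ estimates for the Dirichlet problem on a ball.

**(U)** If $Lu=0$ in a domain $\omega$, $K\subset\omega$ is compact, and $B\subset\omega$ is a ball, then $\|u\|_{L^2(K)}\le C\|u\|_{L^2(B)}^\theta\|u\|_{L^2(\omega)}^{1-\theta}$, with $C$ and $\theta\in(0,1)$ independent of $u$ [ARRV]. In particular, unique continuation holds.

**(M)** A Möbius map $\mathcal M$ transforms $L$, away from its pole, into the operator with scalar conductivity $(\gamma|\mathcal M'|^{2-n})\circ\mathcal M^{-1}$. Sources transform as densities.

**(C)** The Carleman estimate $\|e^{\tau\phi}v\|_{L^2}\le C\|e^{\tau\phi}Lv\|_{L^2}$ holds for large $\tau$ and $v\in H^2$ in each of these cases.

1. $\phi=e\cdot\mathcal M$ with $|e|=1$, and $v$ is supported in a fixed closed ball avoiding the pole of $\mathcal M$.
2. $v$ is supported sufficiently near $y_0$, $\nabla\phi(y_0)\ne0$, and $\operatorname{tr}_\Pi\phi''(y_0)>0$ for every $\Pi\ni\nabla\phi(y_0)$.

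Case 2 is Hörmander's estimate [Hö, Ch. VIII]. By (M), case 1 reduces to $\phi=e\cdot x$. There the usual commutator identity with weight $\tau\phi+M\phi^2$, for $M$ large and fixed, absorbs bounded first-order terms.

We also use that a finite union of relatively closed sets of dimension at most $n-2$ does not disconnect a domain [HW, Chs. III–IV].

**Lemma 1.** Let $\gamma_1$ be piecewise Lipschitz on a domain $Y\subset X_1\cap X_2$.

(a) An $L_1$-solution in $Y$ that vanishes on a nonempty open set vanishes in $Y$.

(b) If $\gamma_1=\gamma_2$ a.e. on $Y$, and $\gamma_1\sim_U\gamma_2$ for a nonempty open $U\subset Y$, then $\gamma_1\sim_Y\gamma_2$.

*Proof.* (a) Let $p\in Y\setminus Z$ lie in the closure of the largest open set where $u=0$. Take $O\ni p$ as in the definition. By (U), $u$ vanishes on one component of $O\setminus\Sigma$. Let $\sigma$ be a Lipschitz conductivity agreeing with $\gamma_1$ on the other component, if there is one. Then $\gamma_1\nabla u=\sigma\nabla u$ a.e. in $O$, so $u=0$ near $p$ by (U). Since $Y\setminus Z$ is connected, (a) follows.

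(b) For $g\in L^2(Y)$, the function $(G_1-G_2)g$ is a solution in $Y$. If $g\in L^2(U)$, it vanishes in $Y$ by (a). By symmetry of $G_j$, it then vanishes on $U$ for every $g\in L^2(Y)$, and hence on $Y$. Every source on $Y$ is an $H^{-1}$ limit of such $g$. ∎

## 3. A local transfer operator

We begin the proof of Theorem C. Let $W$ be a component of the interior of $\{x\in B:\gamma_1=\gamma_2\}$ that meets $U$. Lemma 1 gives $\gamma_1\sim_W\gamma_2$. If $W\ne B$, some ball in $W$ has a boundary point $p\in B\setminus W$. It suffices to prove that $\gamma_1=\gamma_2$ near $p$.

Invert in the boundary of that ball, apply a similarity, and restrict to a neighbourhood of $p$. By (M), we reach the following setting, which is kept through Section 5.

* The $\gamma_j$ are Lipschitz on $O=B_5$.
* The $G_j:L^2(O)\to H^1(O)$ are bounded and symmetric, and $L_jG_jg=g$.
* $D\subset\{x_1\le0\}$ is a closed ball with $0\in\partial D$, and $U=O\setminus D$.
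* On $U$ we have $\gamma_1=\gamma_2$, and $G_1g=G_2g$ for $g\in L^2(U)$.

We must show that $\gamma_1=\gamma_2$ near $0$. Put $U_0=B(4e_1,1/2)$ and $D_c=D\cap\{x_1\ge-c\}$. The caps $D_c$ shrink to $\{0\}$ as $c\to0$. Let $\mathcal S(\omega)$ be the space of $L_1$-solutions in $L^2(\omega)$.

### 3.1 Construction

The first lemma is quantitative Runge approximation, proved as in [RS].

**Lemma 2.** Let $B'\Subset B''\subset B_3$ be concentric balls. There are $C,l>0$ such that, for $u\in\mathcal S(B'')$ of norm one and $t\ge1$, some $g\in L^2(U_0)$ satisfies
$$\|u-G_1g\|_{L^2(B')}\le t^{-1},\qquad \|g\|\le Ct^l.$$

*Proof.* Take $\chi\in C_c^\infty(B'')$ equal to one near $\overline{B'}$. For $f\in L^2(B')$, apply (U) to $G_1f$ in $O\setminus\overline{B'}$. With Young's inequality this gives
$$\Big|\int fu\Big|=\Big|\int G_1f\;L_1(\chi u)\Big|\le t^{-1}\|f\|+Ct^l\|G_1f\|_{L^2(U_0)}.$$
The Hahn–Banach theorem and the symmetry of $G_1$ give $g$. ∎

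**Lemma 3.** There are $\delta\in(0,1/4)$ and a bounded linear map $T:\mathcal S(B_{1/2})\to L^2(B_\delta)$ such that $L_2Tu=0$, and $Tu=u$ on $U\cap B_\delta$.

*Proof.* Let $\|u\|=1$. Apply Lemma 2 with $B'=B_{1/4}$ and $t=2^m$ to obtain $g_m$. The $L_2$-solutions $v_m=G_2(g_{m+1}-g_m)$ satisfy
$$\|v_m\|_{L^2(B_1)}\le C2^{lm},\qquad \|v_m\|_{L^2(U\cap B_{1/4})}\le C2^{-m}.$$
Fix $c<1/4$ with $D_c\subset B_{1/4}$, and put $\delta=c/(6l+6)$. Take $\chi\in C_c^\infty(B_{1/4}\cap\{x_1<2\delta\})$ equal to one near $D_c\cup\overline{B_\delta}$. Apply (C) with $\phi=x_1$ to $\chi v_m$:
$$e^{-\tau\delta}\|v_m\|_{L^2(B_\delta)}\le C\big(e^{2\tau\delta}2^{-m}+e^{-c\tau}2^{lm}\big).$$
Choosing $e^{c\tau}=2^{(l+1)m}$ gives $\|v_m\|_{L^2(B_\delta)}\le C2^{-m/2}$. Set $Tu=\lim G_2g_m$. By (U), the two stated properties determine $Tu$, so $T$ is linear. ∎

Unique continuation also gives
$$T1=1,\qquad TG_1g=G_2g\quad(g\in L^2(U_0)).\tag{1}$$

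For $y\in B_\delta$, let $R(y)$ be the infimum of those $\rho\in(0,2)$ for which there are a neighbourhood $N$ of $y$ and a constant $C$ with
$$\sup_N|Tu|\le C\|u\|_{L^2(B(y,\rho))}\qquad(u\in\mathcal S(B_3)).$$
Then $R$ is upper semicontinuous, $R\le1$, and $R=0$ on $U\cap B_\delta$. We shall show that $R=0$ near $0$.

### 3.2 Two lemmas on weights

**Lemma 4.** Let $\mathcal F_\tau$ be families of $L_2$-solutions on a fixed neighbourhood of $y_0$. Define the upper semicontinuous function
$$h(y)=\limsup_{\tau\to\infty,\ y'\to y}\ \tau^{-1}\log\sup_{v\in\mathcal F_\tau}|v(y')|.$$
Suppose $h\le\Phi$ near $y_0$, where $\Phi\in C^2$ satisfies
$$\operatorname{tr}_\Pi\Phi''(y_0)<0\quad\text{for every }\Pi\ni\nabla\Phi(y_0).\tag{2}$$
Then $h(y_0)<\Phi(y_0)$.

*Proof.* Normalize $y_0=0$ and $\Phi(0)=0$. Let $\Psi$ be the second Taylor polynomial of $\Phi$ plus a small positive multiple of $|y|^2$. We can arrange that $\Psi$ satisfies (2), $\Psi''$ is invertible, and $h<\Psi$ in a punctured neighbourhood of $0$.

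Suppose $\nabla\Psi(0)\ne0$. Let $\chi$ be a cutoff with small support, equal to one near $0$. Near $\operatorname{supp}\nabla\chi$, the function $h-\Psi$ has a negative upper bound. So (C) and (E) give $\|e^{-\tau\Psi}\chi v\|_{L^2}\le e^{-c\tau}$ for $v\in\mathcal F_\tau$ and large $\tau$. By (E), $h(0)<0$.

Suppose $\nabla\Psi(0)=0$ and $h(0)=0$. We use a standard translation argument from viscosity theory. For small $\xi$, the function $h-\Psi(\cdot-\xi)$ attains its maximum over a fixed small closed ball at an interior point. Now (2) holds for all planes, so the first case forces that point to be $\xi$. Hence
$$\Psi(\xi)\ge h(\xi)\ge h(0)-\Psi(-\xi)=-\Psi(\xi).$$
Thus $\Psi\ge0$, contradicting (2). ∎

For a unit vector $e$ and $p\in\mathbb R^n$, put $\nu=e+p$ and $\lambda=|\nu|$, and let $\theta$ be the angle between $\nu$ and $e$. Define
$$m(e,p)=(\lambda-1)^2+\min(1,\lambda)\sin^2\theta,$$
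with $m=1$ when $\nu=0$. This function is continuous, vanishes only for $p=0$ and $p=-2e$, and is asymptotic to $|p|^2$ at infinity. Since $|p|^2=(\lambda-1)^2+2\lambda(1-\cos\theta)$, we have $m\ge|p|^2(1+\cos\theta)/(2\max(1,\lambda))$. Consequently, for some $c_0>0$,
$$m\ge(1-2|p|)|p|^2\ \text{ if }|p|<\tfrac12,\qquad m\ge c_0|p|^2\ \text{ if }|p+2e|\ge\tfrac1{10}.\tag{3}$$

**Lemma 5.** Let $r>0$ be smooth near $y_0$. Put $\rho=r(y_0)$, $p=\nabla r(y_0)$ and $x_0=y_0+\rho e$. Suppose
$$\rho\operatorname{tr}_\Pi r''(y_0)<m(e,p)\quad\text{for all }\Pi.\tag{4}$$
Then there is a Möbius map $\mathcal M$, without a pole in $\overline B(y_0,\rho)$, such that $\phi=e\cdot\mathcal M$ and $\Phi(y)=\max_{\overline B(y,r(y))}\phi$ satisfy $\Phi(y_0)=\phi(x_0)=0$ and (2).

*Proof.* Translate so that $x_0=0$, and let $P$ project onto $e^\perp$. For $\mu>0$ and $z\perp e$, set
$$b=\frac{(1-\mu)e+z}{2\rho},\qquad \mathcal M(x)=\frac{x+b|x|^2}{1+2b\cdot x+|b|^2|x|^2}.$$
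On the ball $|x|^2+2\rho\, e\cdot x\le0$, the numerator of $\phi$ is at most $-\mu|x|^2/(2\rho)$. At the pole it vanishes. So the pole is outside the ball, and $0$ is the unique maximum of $\phi$ on the ball. This maximum is nondegenerate on the sphere, and $\phi$ has no critical points. Hence $\Phi$ is smooth near $y_0$.

Write $\xi=Px$. Up to third-order terms,
$$2\rho\,\phi(x)=2\rho\, e\cdot x+(1-\mu)\big(|\xi|^2-(e\cdot x)^2\big)-2(z\cdot\xi)(e\cdot x).$$
To the same order in $(v,\xi)$, the sphere with centre $y_0+v$ and radius $r(y_0+v)$ is the graph
$$e\cdot x=\nu\cdot v+\tfrac12r''(v,v)-|\xi-Pv|^2/(2\rho).$$
Substituting and maximizing over $\xi$ gives $\nabla\Phi(y_0)=\nu$ and
$$\rho(\Phi''-r'')(v,v)=-|Pv|^2-(1-\mu)(\nu\cdot v)^2+\mu^{-1}|Pv-(\nu\cdot v)z|^2.$$

If $\nu=0$, take $\mu$ large. The trace of the right side on every plane is then at most $-1+1/\mu$, and (2) follows.

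Otherwise take $\mu=1/\lambda$ and $z=P\nu/\lambda^2$. On the plane spanned by $\nu$ and a unit vector $w\perp\nu$, the trace is
$$-\sin^2\theta-(\lambda-1)^2-(\lambda-1)(e\cdot w)^2\le-m(e,p),$$
because $(e\cdot w)^2\le\sin^2\theta$. Again (2) follows. ∎

### 3.3 Shrinking the radius

**Lemma 6.** There is no smooth $r$ near a point $y_0\in D\cap B_\delta$ with the following properties: $R\le r$ near $y_0$; $R(y_0)=r(y_0)=\rho>0$; and every unit vector $e$ satisfies either (4) or $(y_0+\rho e)_1>0$.

*Proof.* Suppose there is one. Fix a small $\eta>0$. For $y$ near $y_0$, there are uniformly bounded $f_y\in L^2(B(y_0,\rho+\eta))$ such that $Tu(y)=\int f_yu$ on $\mathcal S(B_3)$. The potential $V_y=G_1f_y$ is an $L_1$-solution in $O_\eta=O\setminus\overline B(y_0,\rho+\eta)$. By (1),
$$\int V_y\,g=(G_2g)(y)\qquad(g\in L^2(U_0)).\tag{5}$$
In particular, $V_y|_{U_0}$ does not depend on the representing function $f_y$.

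Let $x_0=y_0+\rho e$. We claim that there is $s>0$, independent of small $\eta$, such that $V_y$ extends from $O_\eta\cap B(x_0,s)$ to an $L_1$-solution on $B(x_0,s)$. The extensions will be bounded in $L^2$, uniformly for $y$ near $y_0$.

*Case $(x_0)_1>0$.* By (E), evaluation at $y$ on $L_2$-solutions is represented by uniformly bounded $f_y'\in L^2(B(y_0,\rho/2))$. By (5), $G_2f_y'=V_y$ on $U_0$. Both are $L_1$-solutions on the connected set $O_\eta\cap\{x_1>0\}$, so they agree there. Thus $G_2f'_y$ is the extension.

*Case (4).* Take $\phi,\Phi$ from Lemma 5, and a ball $B^*$ slightly larger than $B(y_0,\rho)$ whose closure avoids the pole. Apply Lemma 4 to
$$\mathcal F_\tau=\{Tu:\ u\in\mathcal S(B_3),\ \|e^{-\tau\phi}u\|_{L^2(B^*)}\le1\}.$$
Since $R\le r$, we have $h\le\Phi$, and therefore $h(y_0)<0$. So there is $b>0$ such that, for $y$ in a fixed neighbourhood of $y_0$ and large $\tau$, the functional $u\mapsto Tu(y)$ is represented by $f_{y,\tau}\in L^2(B^*)$ with
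$$\|e^{\tau\phi}f_{y,\tau}\|_{L^2}\le e^{-2b\tau}.$$
By (5) and (U), $G_1(f_{y,\tau+1}-f_{y,\tau})$ is supported in $\overline{B^*}$. Then (C) gives
$$\|e^{\tau\phi}G_1(f_{y,\tau+1}-f_{y,\tau})\|_{L^2}\le Ce^{-2b\tau}.$$
Put $K=\overline{B^*}\cap\{\phi\le-b\}$. Along integers $\tau$, the functions $G_1f_{y,\tau}$ converge in $L^2(O\setminus K)$ to an $L_1$-solution $\widetilde V_y$. It is uniformly bounded and equals $V_y$ outside $\overline{B^*}$.

Choose $B(x_0,s)\subset O\setminus K$. The gradient curve of $\phi$ from $x_0$ leaves $\overline{B^*}$. After its initial point it has $\phi>0$, so it avoids both $K$ and $\overline B(y_0,\rho)$. For small $\eta$, unique continuation along this curve gives $\widetilde V_y=V_y$ on an open part of the connected set $O_\eta\cap B(x_0,s)$, and hence on all of it. This proves the claim.

By compactness, one $s<\rho$ works for all $x_0$. Fix a small $\eta<s/4$. If two balls $B(x_0,s/4)$ and $B(x_0',s/4)$ meet, then the convex set $B(x_0,s)\cap B(x_0',s)$ meets $O_\eta$, so the two extensions agree on it. Therefore $V_y|_{O_\eta}$ extends, with uniform bounds, to a solution on $O\setminus\overline B(y_0,\rho-s/4)$.

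For $\chi\in C_c^\infty(B_3)$ equal to one near $\overline B(y_0,\rho+\eta)$, we have $Tu(y)=\int V_yL_1(\chi u)$. With the extended $V_y$, this integral is the same for every $\chi$ equal to one near $\overline B(y_0,\rho-s/4)$. Taking $\chi$ supported in $B(y_0,\rho-s/8)$ gives $R(y_0)\le\rho-s/8$, a contradiction. ∎

**Proposition 7.** $R=0$ on an open neighbourhood $N_0$ of $0$.

*Proof.* Choose $c$ with $D_c\subset B_\delta$, and $0<\alpha<\min(c_0/2,1/10)$. Set
$$t(\rho)=\varepsilon\log\rho+\tfrac c2\rho^{1-\alpha},\qquad a(\rho)=\tfrac c2(1-\alpha)\rho^{-\alpha},$$
so that $t'=\varepsilon/\rho+a$. Define $\rho_0$ by $(1-\alpha)a(\rho_0)=2$, and put $s_0=\min(c/2,\rho_0/4)$.

Suppose $R>0$ somewhere in $N_0=B_\delta\cap\{y_1>-s_0\}$. For small $\varepsilon>0$, the maximum $m_0$ of $t(R(y))+y_1$ over $D_c$ then exceeds $-s_0$; here $t(0)=-\infty$. On $y_1=-c$ this function is at most $-c/2$. So a maximizer $y_0$ has $(y_0)_1>-c$ and $\rho=R(y_0)>0$. The function $r(y)=t^{-1}(m_0-y_1)$ touches $R$ from above at $y_0$.

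Its gradient there is $p=-e_1/t'(\rho)$, and $\rho\operatorname{tr}_\Pi r''\le\vartheta|p|^2$, where
$$\vartheta=-\frac{\rho t''}{t'}=1-(1-\alpha)a|p|\le\alpha+\frac{\varepsilon}{\rho a}.$$

If $\rho<\rho_0$, then $|p|<1/2$ and $\vartheta<1-2|p|$. By (3), condition (4) holds for all $e$.

If $\rho\ge\rho_0$, then $\vartheta<c_0$, provided $\varepsilon\le\alpha\rho_0a(\rho_0)$. So (4) holds unless $|p+2e|<1/10$. In that case $|p|>1.9$ and $e\cdot e_1>0.9$. Also $t(\rho)\le\rho a/(1-\alpha)\le0.6\rho$, because $\rho\le1$ and $a\le1/|p|$. Hence
$$(y_0+\rho e)_1>-s_0-0.6\rho+0.9\rho>0.$$
In all cases we contradict Lemma 6. ∎

By compactness and (E), for open $\omega\subset N_0$ and compact $K\subset\omega$,
$$\|Tu\|_{C^1(K)}\le C_{K,\omega}\|u\|_{L^2(\omega)}.\tag{6}$$
Using Lemma 2 on small balls, we extend $T$ by continuity to $L_1$-solutions on arbitrary open subsets of $N_0$. The extension produces $L_2$-solutions, commutes with restriction, satisfies (6), and is the identity on $U$.

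## 4. An estimate on shrinking balls

This section does not involve the conductivities.

Let $\mathcal H_k$ be the homogeneous harmonic polynomials of degree $k$, with inner product $\langle p,q\rangle=p(\partial)q$. This is $d_k$ times the mean of $pq$ over the unit sphere, where $d_0=1$ and $d_{k+1}=(n+2k)d_k$ [ABR, Ch. 5]. Write
$$K=k+1,\qquad\kappa=k+n/2-1.$$

Let $a_i$ denote differentiation of a polynomial in its $i$th variable. Its adjoint on $\mathcal H_k$ is $a_i^*p=x_ip-|x|^2\partial_ip/(2\kappa)$. The $a_i^*$ commute, $\sum(a_i^*)^2=0$, and $\sum|a_ip|^2=k|p|^2$. For $F\in\mathcal H_k^n$, the formula for $a_i^*$ gives
$$|a^*\cdot F|^2=|F|^2+\sum_{i,j}\langle a_iF_j,a_jF_i\rangle-\kappa^{-1}|a\cdot F|^2.\tag{7}$$

On sequences $w=(w_k(y))_{k\ge0}$ with $w_k(y)\in\mathcal H_k$, define the commuting operators
$$\mathcal D_i=\partial_{y_i}+a_i^*,\qquad Q=\sum_i\mathcal D_i^2=\Delta+2a^*\cdot\nabla.$$

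For $M\ge1$, $s>0$, $\psi_*\ge1$ and $0<\varepsilon<1$, put
$$\Theta(t)=\frac{\sqrt{t^2+\varepsilon^2}+t}{\varepsilon^2},\qquad \psi=\psi_*+M|y|^2+\Theta(y_1+s),\qquad r=e^{-\psi}.$$
Then $\psi''\ge MI$. From $\Theta'=\Theta(t^2+\varepsilon^2)^{-1/2}$ and $(t^2+\varepsilon^2)^{-1/2}\le2\Theta$ we get $|\Theta^{(j)}|\le C_j\Theta^{j+1}$. Thus, for fixed $M$ and any fixed polynomial $\mathcal P$ in the derivatives of $\psi$,
$$\sup_{\mathbb R^n} r^{1/2}|\mathcal P|\to0\quad\text{as }\psi_*\to\infty,\ \text{uniformly in }\varepsilon.\tag{8}$$
Finally, set
$$c_k=d_k/K^3,\qquad \|w\|^2=\sum_kc_k\int r^{-2k}|w_k|^2\,dy,\qquad(\Lambda w)_k=Kr^{-1}w_k.$$
Note that $\|a_i^*w\|\le C\|\Lambda w\|$.

**Lemma 8.** If $\psi_*$ is large in terms of $n$ and $M$, then
$$\sqrt M\,\|\Lambda w\|\le C_n\|Qw\|$$
whenever $\|\Lambda^2w\|+\|\Lambda\nabla w\|+\|Qw\|<\infty$.

*Proof.* The hypothesis gives $\|\Delta w\|<\infty$. By truncation, cutoff and mollification, we may assume that $w$ has finitely many nonzero components, all in $C_c^\infty$.

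Put $w_k=c_k^{-1/2}r^{k+2}u_k$, $\beta_{-1}=0$, and
$$\beta_k=\frac{c_{k+1}}{c_k}=(n+2k)\Big(\frac{k+1}{k+2}\Big)^3.$$
Then $\beta_k\asymp\kappa\asymp K$ and $\beta_k-\beta_{k-1}\ge1/4$. In the unweighted norm $\|\cdot\|_0$, we have $\|Qw\|=\|(S+J)u\|_0$, where
$$(Su)_k=r^{-k}\Delta(r^{k+2}u_k),\qquad (Ju)_{k+1}=2\sqrt{\beta_k}\,r^{-k-1}a^*\cdot\nabla(r^{k+2}u_k).$$
Subtracting $\|(S+J)^*u\|_0^2$ gives
$$\|Qw\|^2\ge\|Ju\|_0^2-\|J^*u\|_0^2+\langle[S^*,S]u,u\rangle_0+2\langle[S^*,J]u,u\rangle_0.\tag{9}$$

*The main term.* Fix $k$, and put $v=ru_k$, $\varphi=K\psi$, $\nabla^\pm=\nabla\pm\nabla\varphi$ and $F=\nabla^+v$. Then $\|Ju\|_0^2-\|J^*u\|_0^2=4\sum I_k$, where
$$I_k=\beta_k\|a^*\cdot\nabla^-v\|_0^2-\beta_{k-1}\|a\cdot F\|_0^2.$$
Apply (7) and the identity
$$\int\langle\nabla_j^-f,\nabla_i^-f'\rangle=\int\langle\nabla_i^+f,\nabla_j^+f'\rangle+2\varphi_{ij}\langle f,f'\rangle.$$
The result is
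$$\begin{aligned}I_k={}&\int(\beta_k-\beta_{k-1})|a\cdot F|^2+\frac{\beta_k}{\kappa}\Big(\kappa|F|^2-\sum_{i,j}\langle a_iF_j,a_jF_i\rangle\Big)\\&+2\beta_k\int\Delta\varphi\,|v|^2+(1-\kappa^{-1})\sum_{i,j}\varphi_{ij}\langle a_iv,a_jv\rangle.\end{aligned}$$
The bracket in the first line is nonnegative, because $\sum\langle a_iF_j,a_jF_i\rangle\le k|F|^2$. The last sum vanishes for $k=0$. For $k\ge1$ it is at least $MKk|v|^2$, and $1-\kappa^{-1}\ge1/3$. Hence
$$I_k\ge c\int q(F)+MK^3|v|^2,\qquad q(F)=|a\cdot F|^2+\kappa|F|^2-\sum_{i,j}\langle a_iF_j,a_jF_i\rangle.$$

We have $0\le q(F)\le CK|F|^2$. Integration by parts gives $\int q(\nabla f)=\kappa\int|\nabla f|^2$. Take $f=r^{1/4}v$, so that $\nabla f=r^{1/4}(F-(K+\frac14)v\nabla\psi)$. By (8),
$$\kappa\int|\nabla f|^2\le2\int q(F)+CK^3\int|v|^2.$$
Since $f=r^{5/4}u_k$, another use of (8) yields
$$I_k\ge c_n\int Kr^{5/2}|\nabla u_k|^2+MK^3r^2|u_k|^2.\tag{10}$$

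*The commutators.* Give both $k$ and $\partial_y$ degree one. On the $k$th component, $S$ and $S^*$ are $r^2$ times polynomials of degree two in $(k,\partial_y)$. Their coefficients are polynomials in derivatives of $\psi$, and both have second-order part $r^2\Delta$. Therefore $[S^*,S]$ is a fixed finite sum of terms
$$r^4\,\mathcal P\,k^j\partial^\alpha,\qquad j+|\alpha|\le3,\quad|\alpha|\le2.$$
Put $Y_{k,i}=r(\partial_i-(k+2)\psi_i)$. The component of $[S^*,J]$ from degree $k$ to degree $k+1$ is
$$2\sqrt{\beta_k}\sum_ia_i^*\big((S_{k+1}^*-S_k^*)Y_{k,i}+[S_k^*,Y_{k,i}]\big).$$
The operator in parentheses is a fixed finite sum of terms $r^3\mathcal Pk^j\partial^\alpha$ with $j+|\alpha|\le2$. The norm of $\sqrt{\beta_k}\,a_i^*$ is at most $CK$.

Integrate the second-order terms by parts once. The two commutator terms in (9) are then bounded in absolute value by
$$\sum_k\int r^3\mathcal P\,\big(K|\nabla u_k|^2+K^3|u_k|^2\big)$$
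for a fixed nonnegative polynomial $\mathcal P$. By (8), this is absorbed by (10). Thus
$$\|Qw\|^2\ge cM\sum_kK^3\int r^2|u_k|^2\ge cM\|\Lambda w\|^2.\qquad∎$$

**Lemma 9.** Let $\psi_*$ be large in terms of $n$ and $M$. If $\|\Lambda^2w\|+\|\Lambda\nabla w\|<\infty$ and $Qw=\sum_i\mathcal D_if^i$, then
$$\sqrt M\,\|\Lambda w\|\le C_n\|\Lambda f\|.$$

*Proof.* Assume the right side is finite. For each $k$, solve $(\Delta-K^2r^{-2})z_k=\operatorname{div}f_k$ on $\mathbb R^n$ by the Lax–Milgram theorem, using the form
$$\int\nabla z\cdot\nabla(r^{-2K}z')+K^2r^{-2K-2}zz'.$$
By (8), $|\nabla\log r^{-K}|\le K/(10r)$. So the form is bounded and coercive, uniformly in $k$, for the squared norm $\int r^{-2K}(|\nabla z|^2+K^2r^{-2}|z|^2)$. Summing over $k$ gives
$$\|\Lambda\nabla z\|+\|\Lambda^2z\|\le C\|\Lambda f\|.$$
Hence $Q(w-z)=a^*\cdot f-\Lambda^2z-2a^*\cdot\nabla z$ has norm at most $C\|\Lambda f\|$. Apply Lemma 8 to $w-z$, and use $\|\Lambda z\|\le(\sup r)\|\Lambda^2z\|$ with $\sup r\le M^{-1/2}$. ∎

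## 5. Proof of Theorem C

Fix $s>0$ with $D_{2s}\cup\overline{B_s}\subset N_0$. Choose $\chi\in C_c^\infty(N_0\cap\{y_1<s/10\})$ equal to one near $D_{2s}\cup\overline{B_{s/20}}$. Then
$$\operatorname{supp}\nabla\chi\subset U\cup\{y_1<-2s\}.\tag{11}$$
Use the function $r$ of Section 4. Take $\psi_*$ so large that $|\nabla r|\le1$ and $B^y:=B(y,r(y))\Subset N_0$ for $y$ near $\operatorname{supp}\chi$. Constants written $C_1$ are independent of $M,\psi_*,\varepsilon$.

**Step 1: expanding $\nabla T$.** Write $[u]_y=\|u(y+r(y)\,\cdot)\|_{H^1(B_1)}$. For a harmonic polynomial $h$, let $u_y^h$ be the $L_1$-solution in $B^y$ with boundary values $h$. Then $[u_y^h]_y\asymp[h]_y$, and these solutions are dense among $H^1$ solutions in $B^y$.

For $1\le j\le n$, define $w^j$ by
$$\langle w_k^j(y),p\rangle=\big(\partial_jTu_y^{p(\cdot-y)}\big)(y),\qquad p\in\mathcal H_k.$$
For $h=\sum p_k(\cdot-y)$ we have $[h]_y^2\asymp\sum Kr^{2k}|p_k|^2/d_k$. By duality,
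$$\mathcal N(y):=\Big(\sum_{j,k}\frac{d_k}{K}r^{-2k}|w_k^j|^2\Big)^{1/2}\asymp\sup\big\{|\nabla Tu(y)|:\ L_1u=0\text{ in }B^y,\ [u]_y\le1\big\},\tag{12}$$
with constants independent of $M,\psi_*,\varepsilon$. Moreover, $\sum_j\|\Lambda\chi w^j\|^2=\int\chi^2r^{-2}\mathcal N^2$.

For fixed parameters, we also have $\|\Lambda^2\chi w^j\|<\infty$. Indeed, (6) represents $u\mapsto\partial_jTu(y)$ by some $f\in L^2(B^y)$, uniformly bounded for $y\in\operatorname{supp}\chi$. Solve $L_1V=f$ with $V\in H^2\cap H_0^1(B^y)$. The functional then has boundary density $-\gamma_1\partial_\nu V$, which is uniformly bounded in $H^{1/2}$. This says exactly that $\sum_kd_kKr^{-2k}|w_k^j|^2$ is bounded.

**Step 2: moving the ball.** Fix $h$. We claim that $\dot u=\partial_{y_i}u_y^h$ satisfies
$$[\dot u]_y\le C_1[h]_y\quad\text{for a.e. }y.\tag{13}$$
Let $Z_y(x)=(u_y^h-h)(y+r(y)x)\in H_0^1(B_1)$. The rescaled coefficient $\gamma_1(y+r(y)\,\cdot)$ is Lipschitz in $y$ with values in $L^\infty$. So $y\mapsto Z_y$ is locally Lipschitz into $H^1_0$. The equation $\Delta(u_y^h-h)=-\nabla\log\gamma_1\cdot\nabla u_y^h$ gives
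$$\|Z_y\|_{H^2(B_1)}\le C_1r[h]_y.$$
By the chain rule, for a.e. $y$,
$$\dot u(y+rx)=\partial_{y_i}Z_y(x)-r^{-1}\big(e_i+(\partial_ir)x\big)\cdot\nabla Z_y(x).$$
Thus $\dot u\in H^1(B^y)$. It is an $L_1$-solution, being a local limit of difference quotients of solutions. The first term on the right has zero trace, and the second has $H^1$ norm at most $C_1[h]_y$. The energy estimate proves (13).

**Step 3: a div–curl system.** Locally in $y$, fix a ball $\omega\ni y$ compactly contained in all nearby $B^y$. Regard $\ell_y(u)=Tu(y)$ as an element of $\mathcal S(\omega)^*$. By (6), $\ell$ is locally bounded. Apply the interior $H^2$ estimate to its components in an orthonormal basis and sum. This gives $\ell\in H^2_{\rm loc}$ and
$$\Delta\ell=-\nabla\log\gamma_2\cdot\nabla\ell.$$

The sequence $w^j$ lists the Taylor coefficients at $y$ of the functional $h\mapsto(\partial_j\ell_y)(u_y^h)$. Since $\partial_{y_i}[p(\cdot-y)]=-(a_ip)(\cdot-y)$, the sequence $\mathcal D_iw^j$ lists the coefficients of its derivative
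$$h\longmapsto(\partial_i\partial_j\ell_y)(u_y^h)+(\partial_j\ell_y)(\partial_{y_i}u_y^h).$$
By (12) and (13), the second term is at most $C_1\mathcal N[h]_y$ in absolute value. The first term is symmetric in $i,j$, and its trace is at most $C_1\mathcal N[h]_y$ in absolute value.

Put $W^j=\chi w^j$. The local $H^2$ bound gives $\|\Lambda\mathcal D_iW^j\|<\infty$, so $\|\Lambda\nabla W^j\|<\infty$ by Step 1. We have also shown that
$$\sum_{i,j}\|\Lambda(\mathcal D_iW^j-\mathcal D_jW^i)\|^2+\Big\|\Lambda\sum_i\mathcal D_iW^i\Big\|^2\le C_1\int(\chi^2+|\nabla\chi|^2)r^{-2}\mathcal N^2.$$
Apply Lemma 9 to the identity
$$QW^j=\sum_i\mathcal D_i(\mathcal D_iW^j-\mathcal D_jW^i)+\mathcal D_j\sum_i\mathcal D_iW^i.$$
We obtain
$$M\int\chi^2r^{-2}\mathcal N^2\le C_1\int(\chi^2+|\nabla\chi|^2)r^{-2}\mathcal N^2.$$
Fix $M\ge2C_1$, and then fix $\psi_*$. From now on only $\varepsilon$ varies.

**Step 4: letting $\varepsilon\to0$.** On $\{y_1\le-2s\}$ we have $\Theta(y_1+s)\le1/(2s)$. On this part of $\operatorname{supp}\chi$, the radius $r$ is therefore bounded below, and $\mathcal N\le C$ by (6). On $U$ we have $Tu=u$, so $\mathcal N\le C/r$ by (E).

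For $t>0$, we have $2t/\varepsilon^2\le\Theta(t)\le2t/\varepsilon^2+1/(2t)$. Hence (11) and Step 3 give
$$\int_{B_{s/20}}r^{-2}\mathcal N^2\le C\sup_{\operatorname{supp}\chi}r^{-4}\le Ce^{8.8s/\varepsilon^2}.\tag{14}$$

Choose $L_1$-solutions $u^1,\dots,u^n$ whose gradients are independent on a ball $\omega\subset B_{s/20}$ centred at $0$. By (E), solutions with linear Dirichlet data on a sufficiently small ball have this property. Define a matrix field $A$ by $A\nabla u^i=\nabla Tu^i$. It is continuous and belongs to $W^{1,p}_{\rm loc}(\omega)$ for all finite $p$.

Let $u$ be a solution on an open subset of $\omega$, and let $y$ range over a compact subset $E$ of its domain. Subtract a linear combination of $1,u^1,\dots,u^n$ to cancel the value and gradient of $u$ at $y$. The remainder $\tilde u$ satisfies $[\tilde u]_y\le Cr^{3/2}$. Since $T1=1$, (12) gives, for small $\varepsilon$,
$$|\nabla Tu-A\nabla u|(y)\le Cr^{3/2}\mathcal N(y).$$
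On $B_{s/20}$ we have $r^5\le e^{-9.5s/\varepsilon^2}$. By (14),
$$\int_E|\nabla Tu-A\nabla u|^2\le Ce^{-0.7s/\varepsilon^2}\to0.$$
Thus $\nabla Tu=A\nabla u$ for every local solution $u$.

**Step 5: $A$ is the identity.** Let $y_0\in\omega$, and let $H$ be symmetric and trace-free. Solve $L_1u=0$ in $B(y_0,\rho)$ with boundary values $\frac12H(x-y_0)\cdot(x-y_0)$. As $\rho\to0$, the functions $\rho^{-2}u(y_0+\rho x)$ converge in $H^1(B_1)$ to $\frac12Hx\cdot x$. Since $A\nabla u$ is curl-free, $A(y_0)H$ is symmetric.

For diagonal $H$ this says $A_{ij}H_{jj}=A_{ji}H_{ii}$. Because $n\ge3$, any two diagonal entries of $H$ can be prescribed. So $A(y_0)$ is diagonal in every orthonormal basis, and $A=cI$ for a scalar function $c$.

Taking the curl of $c\nabla u^i$ gives $\nabla c\wedge\nabla u^i=0$ for every $i$. Thus $c$ is constant, and $c=1$ because $T$ is the identity on $U$.

Each $u^i$ therefore solves both equations. It follows that $\nabla\log(\gamma_1/\gamma_2)\cdot\nabla u^i=0$ for all $i$. So $\gamma_1/\gamma_2$ is constant on $\omega$, and it equals one on $\omega\cap U$. This proves Theorem C. ∎

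## 6. Crossing a rough interface

**Lemma 10.** Suppose $\gamma_1\sim_W\gamma_2$. If $b$ vanishes outside $W$ and the functions $\tilde\gamma_j=\gamma_j+b$ are conductivities, then $\tilde\gamma_1\sim_W\tilde\gamma_2$.

*Proof.* Let $\mathsf f$ be a source on $W$, and put $u_1=\widetilde G_1\mathsf f$. Then $\mathsf f'=\mathsf f+\nabla\cdot(b\nabla u_1)$ is a source on $W$, and $u_1=G_1\mathsf f'$. So $u_2=G_2\mathsf f'$ equals $u_1$ a.e. on $W$. Their gradients also agree a.e. there. Hence $b\nabla u_1=b\nabla u_2$, which means that $u_2=\widetilde G_2\mathsf f$. ∎

**Proposition 11.** Suppose $\gamma_1\sim_W\gamma_2$. Let $B\Subset X_1\cap X_2$ be a ball meeting the interior of $W$. If both conductivities are Lipschitz on $E=B\setminus W$, then $\gamma_1\sim_B\gamma_2$.

*Proof.* Let $\sigma_j$ be Lipschitz conductivities with $\gamma_j=\sigma_j$ a.e. on $E$. Replace both $\gamma_j$ by $\sigma_1$ on $W\cap B$. By Lemma 10, this changes neither the hypothesis nor the conclusion. On $B$ we now have
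$$\gamma_1=\sigma_1,\qquad\gamma_2=\sigma_1+d\,1_E,\qquad d=\sigma_2-\sigma_1.$$

We claim that $1_E$ is a.e. constant on every ball $B'\Subset B\cap\{d\ne0\}$.

Otherwise $B'$ contains a density point of $W$ and a density point of $E$. Divide the segment between them into equal steps of length $3\rho$, with $\rho\to0$. For small $\rho$ there are consecutive division points $x_\rho,x'_\rho$ such that
$$|W\cap B(x_\rho,\rho)|\ge\tfrac12|B_\rho|,\qquad|E\cap B(x'_\rho,\rho)|\ge\tfrac12|B_\rho|.$$
Use the averaged pole $g=\rho^{-n}1_{W\cap B(x_\rho,\rho)}$, and set $u_j=G_jg$. On any bounded domain the Green function satisfies $0\le G_j(x,z)\le C|x-z|^{2-n}$ [GW]. Therefore
$$0\le u_j\le C(\rho+|x-x_\rho|)^{2-n}.\tag{15}$$

Fix $0\le\zeta\in C_c^\infty(B')$ equal to one near the segment. By (15) and Caccioppoli's inequality, the $u_j$ are bounded in $H^1$ near $\operatorname{supp}\nabla\zeta$. Since $u_1=u_2$ on $W$, testing the equations with $\zeta u_j$ gives
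$$\int\zeta\gamma_i\nabla u_i\cdot\nabla u_j=\int gu_1+O(1)\qquad(i,j\in\{1,2\}).$$
Consequently
$$\begin{aligned}\int\zeta\gamma_2|\nabla(u_1-u_2)|^2&=\int_E\zeta d\,|\nabla u_1|^2+O(1),\\ \int\zeta\gamma_1|\nabla(u_1-u_2)|^2&=-\int_E\zeta d\,|\nabla u_2|^2+O(1).\end{aligned}$$
As $d$ has one sign on $B'$, one of these identities bounds $\int\zeta|\nabla(u_1-u_2)|^2$. The first identity then gives
$$\int_E\zeta|\nabla u_1|^2=O(1).\tag{16}$$

On the other hand, by (E) and (15), a subsequence of $\rho^{n-2}u_1(x_\rho+\rho\xi)$ converges in $C^1_{\rm loc}(\mathbb R^n)$. The limit $V$ decays at infinity, and $-\Delta V$ is nonnegative, nonzero and supported in $\overline{B_1}$. So $V$ is a Newtonian potential, and $\xi\cdot\nabla V<0$ for $|\xi|>1$. It follows that $|\nabla u_1|\ge c\rho^{1-n}$ on $B(x'_\rho,\rho)$. The integral in (16) is then at least $c\rho^{2-n}$. This contradiction proves the claim.

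Thus $d\,1_E$ agrees a.e. with a function equal to $d$ on some components of $B\cap\{d\ne0\}$ and zero elsewhere. Such a function is Lipschitz on $B$, because a segment leaving a component passes through a zero of $d$. Both conductivities are therefore Lipschitz on $B$. Theorem C and Lemma 1(b) finish the proof. ∎

## 7. Proofs of Theorems A and B

**Proof of Theorem B.** Let $\Sigma_j,Z_j$ be the sets in the definition. The set $Y'=Y\setminus(Z_1\cup Z_2)$ is connected. Consider the largest open subset of $Y'$ on which $\gamma_1=\gamma_2$ a.e., and let $W$ be a component of it meeting $U$. Lemma 1 gives $\gamma_1\sim_W\gamma_2$.

Suppose $F=\partial W\cap Y'$ is nonempty. Start with $N=Y'$. For $j=1,2$ in turn, replace $N$ by $N\setminus\Sigma_j$ if $F\cap N\not\subset\Sigma_j$. The resulting open set contains a point $p\in F$. For each $j$, either $N\cap\Sigma_j=\emptyset$ or $F\cap N\subset\Sigma_j$.

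In the first case, $\gamma_j$ is Lipschitz near $p$. In the second, take a neighbourhood $O_j\subset N$ of $p$ as in the definition. Each component of $O_j\setminus\Sigma_j$ misses $F$, so it lies in $W$ or is disjoint from $W$. At least one lies in $W$. Hence, up to a null set, $O_j\setminus W$ is contained in a single component.

In both cases $\gamma_j$ is Lipschitz on $B\setminus W$ for a small ball $B$ about $p$. Proposition 11 gives $\gamma_1=\gamma_2$ a.e. on $B$. Then $p\in W$, a contradiction. So $W=Y'$, and the theorem follows because $|Y\setminus Y'|=0$. ∎

**Proof of Theorem A.** Put $X_j=\Omega_j\cup B_0$ and $W=B_0\setminus\Omega_1=B_0\setminus\Omega_2$. Extend both conductivities by $1$ on $W$. A partition of unity gives $C_c^\infty(X_j)=C_c^\infty(B_0)+C_c^\infty(\Omega_j)$. For a source $\mathsf f$ on $W$, Dirichlet's principle therefore reads
$$\langle\mathsf f,G_j\mathsf f\rangle=\sup_{f\in C_c^\infty(B_0)}\Big(2\langle\mathsf f,f\rangle-\int_W|\nabla f|^2-\mathcal E_{\Omega_j,\gamma_j}(f)\Big).$$
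The right side does not depend on $j$. Polarization gives $\gamma_1\sim_W\gamma_2$.

Since $W$ has interior points, Proposition 11 gives $\gamma_1\sim_B\gamma_2$ for balls $B\Subset B_0$ exhausting $B_0$. Apply Theorem B on each component of $\Omega_1\cap\Omega_2$ that meets $B_0$. The union $Y^*$ of these components with $B_0$ is a component of $X_1\cap X_2$, and $\gamma_1=\gamma_2$ a.e. on $Y^*$.

We finish with a version of Schiffer's argument for obstacles. Take $0\le g\in C_c^\infty(B_0)$ with $g\ne0$, and put $u_j=G_jg$. By Lemma 1(a), $u_1=u_2$ on $Y^*$. Since $\min(u_1,u_2)\in H_0^1(X_1\cap X_2)$, the function $v=u_j1_{Y^*}$ belongs to $H^1_0(Y^*)$. Testing with $v$ and with $u_j$ gives
$$\int_{Y^*}\gamma_j|\nabla u_j|^2=\int gu_j=\int_{X_j}\gamma_j|\nabla u_j|^2.$$
Thus $u_j=v$, so $u_j$ vanishes quasi-everywhere outside $Y^*$. But $u_j$ is continuous and strictly positive in $X_j$, by De Giorgi–Moser theory. Hence $X_j\setminus Y^*$ has capacity zero for $j=1,2$. Both conclusions follow. ∎

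## References

[A] G. Alessandrini, Singular solutions of elliptic equations and the determination of conductivity by boundary measurements, *J. Differential Equations* 84 (1990).

[ABR] S. Axler, P. Bourdon, W. Ramey, *Harmonic Function Theory*, 2nd ed., Springer, 2001.

[AP] K. Astala, L. Päivärinta, Calderón's inverse conductivity problem in the plane, *Ann. of Math.* 163 (2006).

[ARRV] G. Alessandrini, L. Rondi, E. Rosset, S. Vessella, The stability for the Cauchy problem for elliptic equations, *Inverse Problems* 25 (2009).

[CHR] G. Claret, M. Hinz, A. Rozanova-Pierrat, Poincaré-Steklov operator and Calderón's problem on extension domains, arXiv:2505.03277.

[CJLT] L. Chen, Y. Jiang, H. Liu, L. Tao, Determining $W^{1,n}$ conductivities for Calderón's problem in $\mathbb R^n$, arXiv:2610.01529.

[CR] P. Caro, K. Rogers, Global uniqueness for the Calderón problem with Lipschitz conductivities, *Forum Math. Pi* 4 (2016).

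[D] V. Druskin, The unique solution of the inverse problem in electrical surveying and electric well-logging for piecewise-continuous conductivity, *Izv. Earth Physics* 18 (1982).

[GW] M. Grüter, K.-O. Widman, The Green function for uniformly elliptic equations, *Manuscripta Math.* 37 (1982).

[Ha] B. Haberman, Uniqueness in Calderón's problem for conductivities with unbounded gradient, *Comm. Math. Phys.* 340 (2015).

[Hö] L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963.

[HW] W. Hurewicz, H. Wallman, *Dimension Theory*, Princeton, 1941.

[I1] V. Isakov, On uniqueness of recovery of a discontinuous conductivity coefficient, *Comm. Pure Appl. Math.* 41 (1988).

[I2] V. Isakov, On uniqueness in the inverse conductivity problem with local data, *Inverse Probl. Imaging* 1 (2007).

[KSU] C. Kenig, J. Sjöstrand, G. Uhlmann, The Calderón problem with partial data, *Ann. of Math.* 165 (2007).

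[KV] R. Kohn, M. Vogelius, Determining conductivity by boundary measurements II, *Comm. Pure Appl. Math.* 38 (1985).

[L] M. Liu, Boundary measurements and unique continuation for scalar Hölder conductivities, arXiv:2612.10207.

[O1] OpenAI, Smooth anisotropic uniqueness in the Calderón problem from one boundary patch, preprint, September 2026, github.com/openai/math.

[O2] OpenAI, Nonuniqueness for bounded measurable scalar conductivities in three dimensions, preprint, September 2026, github.com/openai/math.

[PSU] G. Paternain, M. Salo, G. Uhlmann, Invariant distributions, Beurling transforms and tensor tomography in higher dimensions, *Math. Ann.* 363 (2015).

[RS] A. Rüland, M. Salo, Quantitative Runge approximation and inverse problems, *Int. Math. Res. Not.* (2019).

[SU] J. Sylvester, G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem, *Ann. of Math.* 125 (1987).

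[UW] G. Uhlmann, Y. Wang, The partial data Calderón problem in dimension three, arXiv:2606.10247.
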